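\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}
\newcommand{\ai}{\chi'_{a}}

\begin{document}
\title{The Acyclic Edge Coloring Conjecture for graphs of constant girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A proper edge coloring is \emph{acyclic} if every cycle receives at least three colors. The Acyclic Edge Coloring Conjecture asserts that a graph of maximum degree $\Delta$ has such a coloring with $\Delta+2$ colors. Alon, Sudakov and Zaks proved it for girth at least $c\Delta\log\Delta$, and Cai, Perarnau, Reed and Watts obtained $(1+\varepsilon)\Delta$ colors when the girth and the degree are large in terms of $\varepsilon$. We prove that there is an absolute constant $g$ such that every graph of girth at least $g$ has an acyclic edge coloring with $\Delta+1$ colors. This number of colors is optimal for every regular graph of degree at least two. It follows that the Linear Arboricity Conjecture also holds for all graphs of girth at least $g$. For large $\Delta$ the proof allows sparsely placed short cycles, and we deduce that a random $d$-regular graph on $n$ vertices asymptotically almost surely has acyclic chromatic index $d+1$ for all $3\le d\le n^{c}$, where $c>0$ is a constant.
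\end{abstract}

\section{Introduction}

Graphs in this paper are finite and have no loops or parallel edges. A proper edge coloring of a graph $G$ is \emph{acyclic} if it has no dichromatic cycle, and the \emph{acyclic chromatic index} $\ai(G)$ is the smallest number of colors in such a coloring. We write $\Delta(G)$ for the maximum degree of $G$. The \emph{girth} of $G$ is the length of a shortest cycle. Two disjoint perfect matchings always contain a cycle in their union, so a $\Delta$-regular graph with $\Delta\ge2$ needs at least $\Delta+1$ colors.

The central problem on this parameter is the Acyclic Edge Coloring Conjecture, posed independently by Fiam\v{c}\'{\i}k \cite{Fia} and by Alon, Sudakov and Zaks \cite{ASZ}.

\begin{conjecture}[AECC]\label{AECC}
Every graph $G$ satisfies $\ai(G)\le\Delta(G)+2$.
\end{conjecture}

The first linear bound, $64\Delta(G)$, is due to Alon, McDiarmid and Reed \cite{AMR}. Later bounds include $4(\Delta(G)-1)$ by Esperet and Parreau \cite{EP} and $3.142(\Delta(G)-1)+1$ by Kirousis, Livieratos and Singh \cite{KLS}. Most exact results concern graphs of bounded average degree. Andersen, M\'a\v{c}ajov\'a and Maz\'ak \cite{AMM} showed that four colors suffice for connected subcubic graphs other than $K_4$ and $K_{3,3}$. Wang and Zhang \cite{WZ} analyzed the structure of minimal counterexamples, and derived the conjecture for maximum average degree less than four and for several classes of planar graphs. Cranston \cite{Cra} proved that $\ai(G)=\Delta(G)$ for planar graphs of large maximum degree.

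When the average degree is unrestricted, the usual hypothesis is large girth. Under such a hypothesis the conjecture is known if the girth grows with the degree.

\begin{theorem}[Alon, Sudakov and Zaks \cite{ASZ}]\label{thm:ASZ}
There is a constant $c$ such that $\ai(G)\le\Delta(G)+2$ whenever $G$ has girth at least $c\Delta(G)\log\Delta(G)$.
\end{theorem}

For girth independent of the degree, a sequence of improvements (see \cite{MNS,EP,Ber}) led to the following approximate result.

\begin{theorem}[Cai, Perarnau, Reed and Watts \cite{CPRW}]\label{thm:CPRW}
For every $\varepsilon>0$, if the girth and the maximum degree of $G$ are sufficiently large in terms of $\varepsilon$, then $\ai(G)\le(1+\varepsilon)\Delta(G)$.
\end{theorem}

The authors of \cite{CPRW} remark that removing the dependence of the girth on $\varepsilon$ probably requires a new approach. Our main result removes both this dependence and the error term: \emph{there is an absolute constant $g$ such that every graph $G$ of girth at least $g$ satisfies $\ai(G)\le\Delta(G)+1$} (Theorem~\ref{main}).

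The proof has three parts. First, we repeatedly halve the edge set along random trails. After the deletion of a sparse set of vertices, this yields pieces of bounded degree such that the union of any two has girth at least a large multiple of $\log\Delta$. Second, we color these pieces acyclically with $\Delta$ colors in total, again deleting a sparse set. Third, we restore all the deleted vertices with one more color.

Several of the tools are borrowed. Halving along Euler trails is classical in edge coloring \cite{Gab}. Breaking long cycles at an independent transversal comes from Alon \cite{Alon}, and a spare color is used to destroy dichromatic cycles in \cite{ASZ}. As in \cite{MNS}, the girth enters our counting through the fact that the last edges of a cycle are determined by the others.

Section~\ref{SL} contains the structural lemmas. In Section~\ref{App} we prove the main result, deduce the Linear Arboricity Conjecture for girth at least $g$ (Corollary~\ref{LA}), extend the bound to graphs with few short cycles (Theorem~\ref{few}), and apply it to random regular graphs of growing degree (Corollary~\ref{random}).

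\section{Preliminary}

Logarithms have base $2$. In each statement $G$ is a graph of maximum degree at most $\Delta$, where $\Delta\ge3$, and distances are measured in $G$ unless we say otherwise. The ball $B_r(v)$ consists of the vertices at distance at most $r$ from $v$; thus $|B_r(v)|\le\Delta^{r+1}$. A vertex set is \emph{$s$-scattered} if any two of its vertices are at distance more than $s$. It is \emph{$k$-thin} if every ball of radius $13$ contains at most $k$ of its vertices. In particular, a $26$-scattered set is $1$-thin.

We identify an edge set with the graph that it forms. The \emph{width} of an oriented edge set is the maximum of its in-degrees and out-degrees. A \emph{trail} is a walk without repeated edges, and subtrails of a closed trail are read cyclically. A walk is \emph{non-backtracking} if consecutive edges are distinct.

\begin{fact}[Local Lemma; see \cite{MR}]\label{LLL}
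Consider finitely many events, each determined by a specified nonempty set of at most $Q$ variables from a family of independent random variables. Suppose that, for every variable, the probabilities of the events using it sum to at most $1/(4Q)$. Then with positive probability none of the events occurs.
\end{fact}

\begin{fact}[Haxell \cite{Hax}]\label{IT}
If the vertices of a graph of maximum degree at most $b\ge1$ are partitioned into classes of size at least $2b$, then some independent set meets every class.
\end{fact}

\begin{fact}\label{EK}
A graph of maximum degree at most $2q$ has an orientation of width at most $q$. An oriented edge set of width at most $a+b$ can be partitioned into two sets of widths at most $a$ and $b$.
\end{fact}

The first assertion of Fact~\ref{EK} follows from Euler's theorem. The second is K\H{o}nig's edge coloring theorem, applied after each vertex is split into an in-copy and an out-copy.

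\begin{fact}[see {\cite[Section 2]{CPRW}}]\label{reg}
A graph of maximum degree at most $\Delta$ and girth at least $g$ is a subgraph of a $\Delta$-regular graph of girth at least $g$.
\end{fact}

Throughout the paper, $D=2^{20}$ and $s_0=26\cdot3^5$.

\section{Structural lemmas}\label{SL}

The first lemma shows that a thin set of vertices can be restored at the cost of one color.

\begin{lemma}\label{restore}
Let $X$ be a $k$-thin set, where $k\ge1$ and $6k(k-1)<\Delta$. Suppose that $X$ contains every vertex that lies on a cycle of length at most $22$. If $\ai(G-X)\le\Delta$, then $\ai(G)\le\Delta+1$.
\end{lemma}

\begin{proof}
A \emph{link} is a path of length between $1$ and $11$ whose ends are in $X$ and whose inner vertices are not. By the hypothesis on short cycles, two vertices are joined by at most one link. Let $\Gamma$ be the spanning subgraph of $G$ formed by the edges of all links. If a non-backtracking walk of length at most $11$ has both ends in $X$, then its visits to $X$ divide it into links, again by that hypothesis. Hence such a walk lies in $\Gamma$.

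Let $Y$ be the set of vertices at distance at most $2$ from $X$ in $\Gamma$. A \emph{stem} is an edge $yz\notin E(\Gamma)$ traversed from a vertex $y\in Y$. An \emph{outgoing walk} is a non-backtracking walk that begins with a stem.

\begin{claim}\label{out}
No outgoing walk of length at most $7$ ends in $Y$. Two distinct outgoing walks of total length at most $7$ end at distinct vertices.
\end{claim}

\begin{proof}
Take a shortest counterexample to the first assertion. Its inner vertices are outside $Y$, so neither its first nor its last edge belongs to $\Gamma[Y]$. Prolong it at both ends by shortest paths of $\Gamma$ to $X$. These paths lie in $\Gamma[Y]$, so the result is a non-backtracking walk of length at most $11$ with both ends in $X$. It contains a stem, a contradiction.

If two distinct outgoing walks end at the same vertex, remove their longest common final segment. If one of them disappears, the rest of the other ends in $Y$. Otherwise the rest of one, followed by the reverse of the rest of the other, is an outgoing walk ending in $Y$. Both cases contradict the first assertion.
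\end{proof}

For a stem $yz$, let $T_{yz}$ be the graph induced by the last vertices of the outgoing walks of length at most $3$ that begin with $yz$. Apply Claim~\ref{out} to walks of lengths at most $3$ and $4$. It shows that $T_{yz}$ is a tree of depth at most $2$ rooted at $z$, that these trees are disjoint from $Y$ and from each other, and that no edge joins two of them.

Take an acyclic edge coloring of $G-X$ with colors $1,\dots,\Delta$, and uncolor the stems. Then proceed as follows.
\begin{enumerate}
\item[(1)] Color the edges of $\Gamma$ that meet $X$ one at a time. Give each a color in $\{1,\dots,\Delta\}$ that appears on no edge of $\Gamma$ adjacent to it or joined to it by an edge. If $x\in X$ is an end of the current edge, then all these edges lie on links with both ends in $B_{13}(x)$. There are at most $11k(k-1)/2<\Delta$ of them, so a color is available.
\item[(2)] At each $y\in Y$, give the stems distinct colors in $\{1,\dots,\Delta\}$ that do not yet appear at $y$.
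\item[(3)] For each stem $yz$, recolor with $\Delta+1$ all edges of $T_{yz}$ that have the color of $yz$.
\end{enumerate}
The result is a proper edge coloring of $G$. Suppose that it has a dichromatic cycle $C$.

If $C$ uses $\Delta+1$, then every vertex of $C$ lies in one of the trees $T_{yz}$. This is impossible, since their vertices induce a forest. If $C$ contains a stem $yz$, then it continues as $yzz'z''$, where $z'z''$ is an edge of $T_{yz}$ with the color of $yz$. This contradicts (3). So $C$ contains no stem. If $C$ contains a path $xyy'y''$ with $x\in X$, then we obtain successively that $xy$, $yy'$ and $y'y''$ belong to $\Gamma$. The first and third of these edges have the same color, contrary to (1). Therefore $C$ lies in $G-X$ and has kept its original colors, a contradiction.
\end{proof}

The next two lemmas produce scattered sets.

\begin{lemma}\label{hit}
Let $s\ge1$ be an integer and let $X$ be a $3s$-scattered set. Let $\mathcal C$ be a family of connected subgraphs of $G$, each with at least $\Delta^{2s+7}$ vertices, such that every vertex lies in at most $\Delta^2$ of them. Then one can choose a vertex from each member of $\mathcal C$ so that these vertices, together with $X$, form an $s$-scattered set.
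\end{lemma}

\begin{proof}
The balls $B_s(x)$ with $x\in X$ are disjoint, and no edge joins two of them. For $C\in\mathcal C$, let $C^\circ$ be the set of vertices of $C$ outside these balls. As $C$ is connected and is larger than a ball, each ball that meets $C$ has a neighbor in $C^\circ$. Hence $|V(C)|\le(1+\Delta^{s+2})|C^\circ|$, which gives $|C^\circ|\ge\Delta^{s+4}$.

Form a graph on the pairs $(C,v)$ with $v\in C^\circ$, joining two pairs if their vertices are at distance at most $s$. Its maximum degree is at most $\Delta^{s+3}$, so Fact~\ref{IT} applies.
\end{proof}

\begin{lemma}\label{match}
If $G$ is $\Delta$-regular and has girth more than $8s_0+31$, then $G-X$ has a perfect matching for some $s_0$-scattered set $X$.
\end{lemma}

\begin{proof}
By the Gallai--Edmonds theorem \cite{LP}, there is a vertex set $A$ such that every component of $G-A$ is factor-critical and $A$ can be matched into distinct components. Call a component \emph{heavy} if it sends at least $\Delta$ edges to $A$. By Hall's theorem, the heavy components can be matched to distinct vertices of $A$. By the Mendelsohn--Dulmage theorem \cite{LP}, one matching between $A$ and the components covers both $A$ and all the heavy components.

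Let $C$ be an unmatched component, let $v\in V(C)$, and put $r=4s_0+15$. The ball $B_r(v)$ induces a tree with $\Delta$ branches at $v$. Fewer than $\Delta$ edges leave $C$, so one branch lies entirely in $C$. Thus $|V(C)|\ge(\Delta-1)^{r-1}\ge\Delta^{2s_0+7}$. Lemma~\ref{hit} gives an $s_0$-scattered set $X$ with one vertex in each unmatched component. Since the components are factor-critical, the matching extends to a perfect matching of $G-X$.
\end{proof}

We now turn to halving. In Lemmas~\ref{indep} and~\ref{halve}, we assume that $\Delta$ is sufficiently large and that the following holds.
\begin{enumerate}
\item[(H)] The integer $d$ is even and $D\le d\le\Delta$. We are given disjoint oriented edge sets $H_1,H_2,\dots$ of $G$, each of width at most $d$ and of girth more than $300\log\Delta/\log d$.
\end{enumerate}
Put
\[
h=\left\lceil\frac{100\log\Delta}{\log d}\right\rceil,\qquad L=\Delta^{17},\qquad \rho=\lceil\log^2\Delta\rceil,\qquad \theta_d=\tfrac12\exp(100/d).
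\]
Let $H$ be the bipartite graph in which an edge of $H_i$ directed from $u$ to $v$ joins $(u,i,+)$ to $(v,i,-)$, with isolated vertices omitted. We call the vertices of $H$ \emph{nodes}, and say that $(v,i,\pm)$ lies \emph{over} $v$. The graph $H$ has maximum degree at most $d$ and girth more than $2h+2$. At most $\Delta$ nodes lie over any vertex.

Make the following independent random choices. Mark each vertex of $G$ with probability $\Delta^{-15}$. At each node, add dummy items to the incident edges to obtain exactly $d$ items, and choose a uniformly random partition of them into pairs. Toss a fair coin for each edge of $G$.

A \emph{transition} is a chosen pair of two edges at a node over an unmarked vertex. Following the transitions decomposes $H$ into open and closed trails, called \emph{strands}. Each edge of $G$ outside $H$ is a strand by itself. Closed strands have even length, because $H$ is bipartite. Define $\beta\colon E(G)\to\{0,1\}$ as follows: the least edge of each strand, in a fixed order of $E(G)$, receives the value of its coin, and the values alternate along the strand. At a node over an unmarked vertex, each value then appears at most $d/2$ times.

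A \emph{pattern} $\sigma$ prescribes a value in $\{0,1\}$ for each edge of a set $S\subseteq E(G)$, where $|S|\le\Delta$ and $S$ has maximum degree at most two. We write $|\sigma|=|S|$. The next lemma says that $\beta$ matches a pattern hardly more often than independent coins would.

\begin{lemma}\label{indep}
Let $\sigma$ be a pattern on $S$. Let $\Omega$ be a set of at most $L$ vertices, all at distance more than $h$ from the vertices of $S$, and condition on arbitrary marks and pairings over $\Omega$. Then the probability that $\beta$ agrees with $\sigma$ and every strand containing an edge of $S$ has at most $L$ edges is at most $\theta_d^{|\sigma|}$.
\end{lemma}

\begin{proof}
A \emph{return} is a subtrail $x_0e_0x_1e_1\dots x_ke_kx_{k+1}$ of a strand in $H$ such that $1\le k\le L$, $e_0\in S$, the nodes $x_1,\dots,x_k$ are distinct and not over $\Omega$, and one of the following holds:
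\[
\text{(a) } e_k\in S;\qquad \text{(b) } x_{k+1}\text{ lies over }\Omega;\qquad \text{(c) } x_{k+1}=x_j\text{ for some }1\le j\le k.
\]
It uses the transitions at $x_1,\dots,x_k$. We call returns \emph{disjoint} if they use no common transition. A strand with at most $L$ edges, $a\ge1$ of them in $S$, contains $a-1$ disjoint returns with distinct first edges. Indeed, traverse it once, and from each edge of $S$ but the last, go forward until one of (a)--(c) first holds.

A return is \emph{short} if $k\le h$. In that case it is a path satisfying (a), and its \emph{type} is this directed path. The type of any other return consists of $e_0$, $x_1$, $k$, and either the node $x_{k+1}$, in cases (a) and (b), or else the index $j$. In the last case $j<k-h$, by the girth of $H$.

Put $k'=\min\{k,h\}$. In all cases the type and the nodes $x_1,\dots,x_{k-k'+1}$ determine $x_{k+1}$. By the girth of $H$, they therefore determine the last $k'$ edges. We call the last $k'$ transitions \emph{forced}, and give the type $\tau$ the weight $w(\tau)=(3/d)^{k'}$.

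\begin{claim}\label{types}
Let $\mathcal T$ be a set of types, and let $\mathcal E$ be the event that they are the types of pairwise disjoint returns. Then $\Pr(\mathcal E)\le\prod_{\tau\in\mathcal T}w(\tau)$.
\end{claim}

\begin{proof}
We average over orders of exposure, as in Radhakrishnan's proof of Bregman's theorem \cite{Rad}. Condition on all the marks, and fix an order $\pi$ of $\mathcal T$. Follow the required returns in this order from their prescribed starts, revealing one pair at a time, and stop as soon as $\mathcal E$ is seen to fail. In particular, stop on reaching a pair that is already revealed, or on needing a pair over $\Omega$.

When the $j$th pair at a node is revealed, the partner of the incoming edge is uniform among $d-2j+1$ items. Let $W_\pi$ be the product of these numbers over the forced transitions. At a forced transition at most one outcome is compatible with $\mathcal E$. Taking conditional expectations step by step gives
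\begin{equation}\label{mart}
\mathbb E[W_\pi\mathbf 1_{\mathcal E}]\le1.
\end{equation}

Now fix an outcome in $\mathcal E$ and choose $\pi$ uniformly at random. Suppose that $b$ of the returns have a transition at a given node. Each has just one, so $b\le d/2$ and the rank $j$ of each of these transitions is uniform in $\{1,\dots,b\}$. The mean of $\log(d-2j+1)$ is thus at least
\[
\frac2d\log\bigl((d-1)(d-3)\cdots1\bigr)\ge\frac1d\log\bigl((d-1)!\bigr)\ge\log\frac d3 .
\]
By Jensen's inequality, the mean of $W_\pi$ is at least $\prod_{\tau\in\mathcal T}w(\tau)^{-1}$. Averaging \eqref{mart} over $\pi$ proves the claim.
\end{proof}

\begin{claim}\label{total}
The total weight of all possible types is at most $100|S|/d$.
\end{claim}

\begin{proof}
There are at most $2|S|L(2|S|+\Delta L+L)\le6|S|\Delta^{35}$ types with $k>h$. Each has weight $(3/d)^h\le d^{-h/2}\le\Delta^{-50}$, so together they contribute at most $|S|/d$.

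Let $H'$ be the union of all paths in $H$ of length at most $h+1$ whose first and last edges lie in $S$. Such a path is determined by its ends, so $H'$ has at most $4|S|^2(h+2)\le\Delta^3$ nodes. By the girth of $H$, a subgraph of minimum degree at least $\sqrt d+1$ would have at least $d^{h/2}>\Delta^3$ nodes. Hence $H'$ has an auxiliary orientation with out-degrees at most $2\sqrt d$.

The inner path $x_1\dots x_k$ of a short type has length $j=k-1$, and its ends are among the at most $2|S|$ nodes incident with $S$. From one of its ends, at least half of its edges are traversed forwards. So the number of choices for $x_1\dots x_k$ is at most
\[
2\cdot2|S|\cdot2^j(2\sqrt d)^{j/2}d^{j/2}\le4|S|(3d^{3/4})^j .
\]
There are at most four choices for $e_0$ and $e_k$. As $d\ge2^{20}$, the short types contribute at most
\[
16|S|\cdot\frac3d\sum_{j\ge0}(9d^{-1/4})^j\le\frac{96|S|}d. \qedhere
\]
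\end{proof}

Suppose that the marks and pairings are given, and that $S$ is covered by exactly $|S|-z$ strands, each with at most $L$ edges. Then $\beta$ agrees with $\sigma$ with probability at most $2^{z-|S|}$. Moreover, there are $z$ disjoint returns of distinct types, so at least $2^z$ sets $\mathcal T$ satisfy the event of Claim~\ref{types}. By the two claims, the probability in the lemma is at most
\[
2^{-|S|}\sum_{\mathcal T}\prod_{\tau\in\mathcal T}w(\tau)\le2^{-|S|}\exp\Bigl(\sum_\tau w(\tau)\Bigr)\le\theta_d^{|S|}. \qedhere
\]
\end{proof}

We need one outcome that is good near every vertex at once.

\begin{lemma}\label{halve}
Assume \emph{(H)}. For each vertex $v$ and each pattern $\sigma$ whose edges lie inside $B_\rho(v)$, let $c_{v,\sigma}\ge0$ be given. Then there are a map $\beta\colon E(G)\to\{0,1\}$ and a $\log^3\Delta$-thin set $Z$ with the following properties.
\begin{enumerate}
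\item[\rm(a)] For every $i$, the edges of $H_i-Z$ with a given value of $\beta$ form a set of width at most $d/2$.
\item[\rm(b)] For every vertex $v$,
\[
\sum_{\sigma:\ \beta\text{ agrees with }\sigma}c_{v,\sigma}\le\Delta^{6\rho}\sum_\sigma c_{v,\sigma}\theta_d^{|\sigma|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Use the random map $\beta$ above, and let $Z$ be the set of marked vertices. Then (a) always holds. Assign each edge to one of its ends. The variable of a vertex consists of its mark, the pairings over it, and the coins of its edges. We apply Fact~\ref{LLL} with $Q=\Delta^{3\rho}$ to three kinds of events. For each kind we show that the events using the variable of a fixed vertex $u$ have total probability $o(1/Q)$.

\smallskip\noindent\emph{Long strands.} For each trail of $H$ with $L+1$ edges, take the event that it is a subtrail of a strand. This event uses the vertices under the inner nodes of the trail. Given the pairings, at most $\Delta L$ such trails follow the pairings and have an inner node over $u$. Each of them passes through at least $L/\Delta$ distinct vertices that must be unmarked. The total probability is therefore at most $\Delta L(1-\Delta^{-15})^{L/\Delta}\le\Delta L\exp(-\Delta)$.

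\smallskip\noindent\emph{Too many marks.} For each $v$, take the event that $B_{13}(v)$ contains more than $\log^3\Delta$ marked vertices. It has probability at most $\Delta^{-\log^3\Delta}$, and at most $\Delta^{14}$ of these events use $u$.

\smallskip\noindent\emph{Failure of} (b). Let $A_v$ be the event that (b) fails at $v$ and that all strands visiting $B_{2\rho}(v)$ have at most $L$ edges. Let $R_v$ consist of $B_{2\rho}(v)$ and all vertices of $G$ visited by these strands. On $A_v$ we have $|R_v|\le Q$. We take the events $A_v\cap\{R_v=R\}$, each of which is determined by the variables of $R$. The sum to be bounded is
\[
\sum_v\Pr(A_v\text{ and }u\in R_v).
\]
Lemma~\ref{indep} with $\Omega=\emptyset$ and Markov's inequality give $\Pr(A_v)\le\Delta^{-6\rho}$. So the vertices $v\in B_{2\rho}(u)$ contribute at most $\Delta^{1-4\rho}$.

Suppose that $u\in R_v\setminus B_{2\rho}(v)$. Then, for some edge $e$ at $u$ and some $k\le L$, leaving $u$ along $e$ and following the strand visits $u,u_1,\dots,u_k$, where only $u_k$ lies in $B_{2\rho}(v)$. Fix $e$ and $k$, and reveal the marks and pairings over $u_1,\dots,u_{k-1}$ in turn. If the strand does not end earlier, this determines $u_k$, and leaves at most $\Delta^{2\rho+1}$ vertices $v$ with the property just described. For each of them, the set $\Omega=\{u_1,\dots,u_{k-1}\}$ is at distance more than $\rho>h$ from $B_\rho(v)$. Lemma~\ref{indep} and Markov's inequality bound the conditional probability of $A_v$ by $\Delta^{-6\rho}$. Summing over $e$ and $k$, the whole sum is at most $(1+\Delta L)\Delta^{1-4\rho}=o(1/Q)$.

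\smallskip
An outcome avoiding all three kinds of events has the required properties.
\end{proof}

Repeated halving turns constant girth into logarithmic girth. The widths of the resulting pieces add up to the original width, so no color is lost.

\begin{lemma}\label{amplify}
For every $K\ge1$ there is $g_1$ such that the following holds for all sufficiently large $\Delta$. Let $G$ have girth at least $g_1$, let $M$ be a matching, and let $E_0\subseteq E(G)\setminus M$ be an oriented edge set of width at most $q=\lfloor\Delta/2\rfloor$. Then there are a $\log^6\Delta$-thin set $X$ and a partition of $E_0-X$ into sets $G_1,\dots,G_m$ such that
\begin{enumerate}
\item[\rm(a)] $G_i$ has width at most $q_i$, where the $q_i$ are integers with $2\le q_i\le2D$ and $\sum_iq_i=q$;
\item[\rm(b)] $(G_i\cup G_j\cup M)-X$ has girth more than $K\log\Delta$ for all $i$ and $j$.
\end{enumerate}
\end{lemma}

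\begin{proof}
Let $N$ be the power of two with $q/2<N\le q$, and write $N=2^JD$. Put
\[
A=\max\{300,\lceil20K\rceil\},\qquad a=2A+19,\qquad g_1=4a+1.
\]
For $0\le j\le J$, put $d_j=N/2^j$ and $\ell_j=A\log\Delta/\log d_j$. Note that $\ell_J\ge K\log\Delta$ and that $\ell_j\le A\log\Delta$ for all $j$.

Every edge of $G$ will receive two binary words of length $J$. They are chosen in two rounds of $J$ steps, one bit for each edge at each step. A \emph{label of level $j$} is a pair $(i,w)$ with $i\in\{1,2\}$ and $w\in\{0,1\}^j$. An edge \emph{has} this label once its $i$th word is known to begin with $w$.

A \emph{labeled cycle} of level $j$ is a cycle $C$ of $G$ of length at most $\ell_j$, together with a label of level $j$ on each edge outside $M$, such that at most three distinct labels are used. It \emph{occurs} if each of these edges has its label. Its \emph{mass} is $(2\cdot2^{-j})^{|E(C)\setminus M|}$.

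\begin{claim}\label{mass}
For every vertex $v$, the labeled cycles meeting $B_{13}(v)$ have total mass at most $1/\Delta$.
\end{claim}

\begin{proof}
There are at most $\Delta^{18}$ ways to choose the level $j$, the length $\ell$, an initial vertex in $B_{13}(v)$, and three labels. Fix these, and sum over the assignments of the labels. An edge of $M$ contributes the factor $1$, and any other edge contributes at most $6d_j/N\le30d_j/\Delta$. The factors of the edges at any vertex sum to at most $31d_j$. Hence the choices for the first $\ell-2a$ edges contribute at most $(31d_j)^{\ell-2a}$.

The last $2a$ edges are then determined, since the girth exceeds $4a$. At least $a$ of them lie outside $M$, so they contribute at most $(31d_j)^{2a}\Delta^{-a}$. The product is at most $d_j^{2\ell_j}\Delta^{-a}=\Delta^{2A-a}=\Delta^{-19}$.
\end{proof}

Let $t=\lceil\log^4\Delta\rceil$. A \emph{cluster at $v$} is a set of $t$ vertex-disjoint labeled cycles, of any levels, each meeting $B_{13}(v)$. A cluster prescribes certain bits. At any time, its \emph{value} is $0$ if a bit already chosen disagrees with it. Otherwise its value is a product with one factor for each prescribed bit not yet chosen, the factor being $\theta_{d_{j-1}}$ for the $j$th bit of a word. Let $\Psi_v$ be the total value of the clusters at $v$. Since $\exp(\sum_j100/d_j)<2$, Claim~\ref{mass} shows that initially $\Psi_v\le\Delta^{-t}$.

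We build $X$ along with the words, starting from the empty set. Round $i$ begins with a set $F_i\subseteq E_0$ of width at most $N$. After $j$ steps of this round, its \emph{blocks} are the classes into which the labels $(i,w)$ of level $j$ divide $F_i-X$. We maintain that each block has width at most $d_j$. Before each step, and once more after the very last step, we \emph{clean}: as long as some occurring labeled cycle is disjoint from $X$, we add its vertices to $X$.

After cleaning, each block has girth more than $\ell_j$, so the blocks satisfy (H) with $d=d_j$. The bits that a cluster at $v$ prescribes for the coming step form a pattern inside $B_\rho(v)$, because the cluster consists of $t$ disjoint cycles of length at most $A\log\Delta$. Thus the next value of $\Psi_v$ has the form of the left side of Lemma~\ref{halve}(b), with coefficients for which $\sum_\sigma c_{v,\sigma}\theta_{d_j}^{|\sigma|}$ is the present value of $\Psi_v$. Take the next bits from Lemma~\ref{halve}, and add its set $Z$ to $X$. The new blocks have width at most $d_{j+1}$, and each $\Psi_v$ is multiplied by at most $\Delta^{6\rho}$.

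It remains to specify $F_1$ and $F_2$. By Fact~\ref{EK}, split $E_0$ into $F_1$ and $F'$, of widths at most $N$ and $q-N$. The first round produces $N/D$ blocks of width at most $D$. Write $q-N=bD+r$ with $0\le r<D$; then $b<N/D$. Set aside $b$ blocks. Split one more block into parts of widths at most $r$ and $D-r$, and set aside the first part. The remaining edges, together with $F'$, form a set $F_2$ of width at most $N$. The second round produces $N/D$ further blocks. Merge the part of width at most $r$ into one of them.

These $N/D$ sets and the $b$ blocks set aside, with the final set $X$ deleted, are $G_1,\dots,G_m$. They satisfy (a). A cycle violating (b) would be an occurring labeled cycle of level $J$ disjoint from $X$, and the last cleaning leaves none.

Finally, $\Psi_v\le\Delta^{12J\rho-t}<1$ at the end. The cycles removed in the cleanings are vertex-disjoint, and $t$ of them meeting $B_{13}(v)$ would form a cluster of value $1$. Therefore
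\[
|X\cap B_{13}(v)|\le tA\log\Delta+2J\log^3\Delta\le\log^6\Delta. \qedhere
\]
\end{proof}

Our last lemma colors such a decomposition. It does not require $\Delta$ to be large.

\begin{lemma}\label{color}
There is an absolute constant $K$ with the following property. Let $\Delta\ge4$, and let $M,G_1,\dots,G_m$ be disjoint edge sets of $G$ such that
\begin{enumerate}
\item[\rm(a)] $M$ is a matching, and $M=\emptyset$ if $\Delta$ is even;
\item[\rm(b)] $G_i$ is oriented with width at most $q_i$, where the $q_i$ are integers with $2\le q_i\le2D$ and $\sum_iq_i=\lfloor\Delta/2\rfloor$;
\item[\rm(c)] $U_{ij}=G_i\cup G_j\cup M$ has girth more than $K\log\Delta$ for all $i$ and $j$.
\end{enumerate}
Then every $s_0$-scattered set $X_0$ is contained in a $26$-scattered set $X$ such that $(M\cup G_1\cup\dots\cup G_m)-X$ has an acyclic edge coloring with $\Delta$ colors.
\end{lemma}

\begin{proof}
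Put $\lambda=4\Delta^{2s_0+7}$. By Fact~\ref{EK}, split each $G_i$ into $q_i$ sets of maximum degree at most two, called \emph{layers}. We shall change the layers and delete vertices, but $U_{ij}$ always denotes the original graph. A path $R$ in $G_i$ is \emph{$a$-convex} if, for every $j$, each path of $U_{ij}$ of length at most $a$ with both ends on $R$ is a subpath of $R$. Subpaths of an $a$-convex path are $a$-convex.

We use three operations, each driven by independent fair coins. Each produces \emph{new trails}, and for each we specify \emph{candidates}, which include all paths that can be subtrails of new trails.

\smallskip\noindent\emph{Pairing.} We are given disjoint pairs of layers, each pair lying in one $G_i$. Orient the union $F$ of each pair with width at most $2$. At each vertex of $F$, add dummies to obtain two incoming and two outgoing items, and let a coin select one of the two bijections between them. The new trails are the maximal trails of $F$ that follow these bijections. The candidates are the directed paths of $F$. This operation has no input paths.

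\smallskip\noindent\emph{Splitting.} This follows a pairing and a deletion of vertices, after which the remains of the trails of that pairing are paths. These are the \emph{input paths}. A coin for each input path selects one of its two proper colorings with $0$ and $1$. In each $F$, the two color classes have maximum degree at most two, and they replace the two old layers. The new trails are their components. The candidates are the paths of $F$ in which consecutive edges lie on different input paths.

\smallskip\noindent\emph{Coloring.} This is applied when all components of all layers are paths, and these are the input paths. Each layer has two colors of its own, and $M$ has one more if $\Delta$ is odd. A coin for each input path selects one of its two proper colorings with the colors of its layer. The new trails are the components of the unions of two color classes that do not come from the same layer. The candidates are the paths that alternate between two layers, or between a layer and $M$.

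\smallskip
Give the edges of $M$ weight $1$ and all other edges weight $1/2$. Let $w(P)$ be the product of the weights on a path $P$. Call $P$ \emph{fresh} if no two of its edges lie on the same input path. The following statements are immediate for all three operations.
\begin{enumerate}
\item[(i)] The candidates form at most $\Delta^2$ families, one for each $F$ or each alternating pair, and each family lies in some $U_{ij}$. The edges that prolong a candidate within its family at a given end have total weight at most $1$.
\item[(ii)] A fresh candidate $P$ is a subtrail of a new trail with probability at most $4w(P)$. This event uses at most $|E(P)|$ coins, each belonging to a vertex of $P$ or to an input path that meets $P$.
\item[(iii)] Consecutive edges of a new trail do not lie on the same input path.
\end{enumerate}

\begin{claim}\label{convex}
For every $c\ge1$ there is $c'\ge c$, depending only on $c$, with the following property. Suppose that $K\ge2c'$, and that all input paths have at most $\lambda$ edges and are $c'\log\Delta$-convex. Then the coins can be chosen so that every subtrail of a new trail with at most $\lambda$ edges is a path. For pairing and splitting, these paths are moreover $c\log\Delta$-convex.
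\end{claim}

\begin{proof}
Put $a=c\log\Delta\ge2$. Call two vertices \emph{related} if they are at distance at most $a$ in some $U_{ij}$, or lie on a common input path. Each vertex is related to at most
\[
W=\Delta^2(8D+1)^{a+1}+\Delta(\lambda+1)
\]
vertices. Let $r$ be the least integer with $2^r\ge32\Delta^3\lambda^4W$. There is a constant $c'\ge c$, depending only on $c$, such that $4r+2\le c'\log\Delta$.

For each fresh candidate with related ends and length between $4r$ and $\lambda$, declare it a bad event that the candidate is a subtrail of a new trail. We bound the total weight of such candidates through a vertex $x$, for a fixed family and a fixed length $k$. Traverse each from an end nearest to $x$ along the path, so that its first $k-2r$ edges form a path containing $x$. Choose the position of $x$ and an edge at $x$, and prolong in both directions. By (i), these initial paths have total weight at most $\lambda\Delta$. There are at most $W$ choices for the last vertex. This vertex determines the last $2r$ edges by (c), and they have weight at most $2^{-r}$ because $M$ is a matching.

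Summing over families and lengths gives at most $\Delta^3\lambda^2W2^{-r}$. By (ii), the bad events using a given coin have total probability at most
\[
4(\lambda+1)\Delta^3\lambda^2W2^{-r}\le\frac1{4\lambda}.
\]
By Fact~\ref{LLL}, we can choose the coins so that no bad event occurs.

Suppose that some subtrail $T$ of a new trail has at most $\lambda$ edges and is not a fresh path. Choose $T$ shortest. By (iii) it has at least three edges. Either $T$ is a cycle, or its first and last edges lie on the same input path $R$. In both cases, removing the first and last edges leaves a fresh candidate $T'$ with related ends. Hence $T'$ has fewer than $4r$ edges. By (c), $T$ is not a cycle. The convexity of $R$ now gives $T'\subseteq R$, contrary to (iii).

So every such $T$ is a fresh path. If two vertices of $T$ are joined by a path $P$ of length at most $a$ in some $U_{ij}\supseteq T$, then they are related. The subpath of $T$ between them therefore has fewer than $4r$ edges. Since $4r+a\le K\log\Delta$, it equals $P$.
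\end{proof}

Start with $X=X_0$. After each operation, enlarge $X$ as follows. Divide every new trail with more than $\lambda$ edges into consecutive segments with between $\lambda/4$ and $\lambda/2$ edges. By Claim~\ref{convex}, the segments are paths. An edge lies on at most $\Delta$ new trails, so a vertex lies on at most $\Delta^2$ segments. If $X$ is $3s$-scattered, where $s\le s_0$, then Lemma~\ref{hit} extends it to an $s$-scattered set meeting every segment. Delete this set. Each remaining piece of a new trail has at most $\lambda$ edges, so Claim~\ref{convex} applies to it.

We perform five operations. First pair and split the layers of each $G_i$ two at a time, leaving one out if $q_i$ is odd. Next, for each odd $q_i$, pair and split the omitted layer together with another layer of $G_i$. Finally, color.

Put $c_5=1$ and $c_{n-1}=c_n'$ for $n=5,\dots,1$, and let $K=2c_0$. In the $n$th operation, use Claim~\ref{convex} with $c=c_n$. Its input paths, if any, are subpaths of those left by earlier operations, so they have at most $\lambda$ edges and are $c_{n-1}\log\Delta$-convex, as required. At the end $X$ is $26$-scattered, since $s_0=26\cdot3^5$. The coloring is proper and uses at most $\Delta$ colors. Two colors from the same layer induce pieces of input paths, and any other two colors induce pieces of new trails. All of these are paths.
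\end{proof}

\section{Applications}\label{App}

We first combine the lemmas to show that $\Delta$ colors suffice outside a thin set.

\begin{theorem}\label{delete}
There are absolute constants $g>22$ and $\Delta_1$ with the following property. Let $\Delta\ge4$, and put $k=1$ if $\Delta<\Delta_1$ and $k=\log^6\Delta+1$ otherwise. Then $6k(k-1)<\Delta$, and every graph $G$ of maximum degree at most $\Delta$ and girth at least $g$ has a $k$-thin set $X$ with $\ai(G-X)\le\Delta$.
\end{theorem}

\begin{proof}
Take $K$ from Lemma~\ref{color}, and then $g_1$ from Lemma~\ref{amplify}. Choose $\Delta_1$ so that Lemma~\ref{amplify} and the inequality $6k(k-1)<\Delta$ hold for all $\Delta\ge\Delta_1$. Let
\[
g>\max\{g_1,\ K\log\Delta_1,\ 8s_0+31\}.
\]
A thin set remains thin when restricted to a subgraph, so by Fact~\ref{reg} we may assume that $G$ is $\Delta$-regular.

If $\Delta$ is even, let $X_0$ and $M$ be empty. If $\Delta$ is odd, use Lemma~\ref{match} to choose an $s_0$-scattered set $X_0$ and a perfect matching $M$ of $G-X_0$. In both cases $E_0=E(G-X_0)\setminus M$ has maximum degree at most $2q$, where $q=\lfloor\Delta/2\rfloor\ge2$. Orient it with width at most $q$.

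If $\Delta<\Delta_1$, write $q$ as a sum of twos and threes and split $E_0$ accordingly, by Fact~\ref{EK}. Since $g>K\log\Delta$, Lemma~\ref{color} gives the required $1$-thin set.

If $\Delta\ge\Delta_1$, Lemma~\ref{amplify} gives a $\log^6\Delta$-thin set $X_1$ and sets $G_1,\dots,G_m$. Apply Lemma~\ref{color} to these sets and the matching $M-X_1$, obtaining a $1$-thin set $X_2\supseteq X_0$. Then $X=X_1\cup X_2$ is as required.
\end{proof}

From now on, $g$ denotes the constant of Theorem~\ref{delete}.

\begin{theorem}\label{main}
Every graph $G$ of girth at least $g$ satisfies $\ai(G)\le\Delta(G)+1$. Equality holds if $G$ is regular of degree at least two.
\end{theorem}

\begin{proof}
The bound is clear for $\Delta(G)\le2$, and for $\Delta(G)=3$ it follows from the theorem of \cite{AMM} quoted in the introduction. For $\Delta(G)\ge4$, apply Theorem~\ref{delete} and then Lemma~\ref{restore}. The lower bound for regular graphs was noted in the introduction.
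\end{proof}

The \emph{linear arboricity} $\operatorname{la}(G)$ is the least number of forests of maximum degree at most two that partition $E(G)$. The Linear Arboricity Conjecture of Akiyama, Exoo and Harary \cite{AEH} states that $\operatorname{la}(G)\le\lceil(\Delta(G)+1)/2\rceil$. Alon \cite{Alon} proved it for even $\Delta(G)$ and girth at least $50\Delta(G)$, and a recent preprint of Mishra \cite{Mis} lowers the required girth to $\Delta(G)$. Grouping the colors of Theorem~\ref{main} in pairs gives the conjecture under a girth condition that does not depend on the degree.

\begin{corollary}\label{LA}
Every graph $G$ of girth at least $g$ satisfies $\operatorname{la}(G)\le\lceil(\Delta(G)+1)/2\rceil$.
\end{corollary}

When the degree is large, short cycles may be present, provided that few of them are close together.

\begin{theorem}\label{few}
There is a constant $\Delta_2$ with the following property. If $G$ has maximum degree $\Delta\ge\Delta_2$, and the vertices that lie on cycles of length less than $g$ form a $\Delta^{1/3}$-thin set, then $\ai(G)\le\Delta+1$.
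\end{theorem}

\begin{proof}
Let $Z$ be this set of vertices, and obtain $G'$ from $G$ by deleting the edges with both ends in $Z$. Then $G'$ has girth at least $g$. Theorem~\ref{delete} gives a set $X'$ that is $(\log^6\Delta+1)$-thin in $G'$ and satisfies $\ai(G'-X')\le\Delta$.

A path of $G$ lies in $G'$ from its last vertex in $Z$ onwards. Hence $B_{13}(v)$ is covered by the balls of radius $13$ in $G'$ centered at $v$ and at the vertices of $Z\cap B_{13}(v)$. It follows that $X=X'\cup Z$ is $k$-thin in $G$, where $k=(\Delta^{1/3}+1)(\log^6\Delta+2)$. For large $\Delta$ we have $6k(k-1)<\Delta$. As $G-X\subseteq G'-X'$, Lemma~\ref{restore} applies.
\end{proof}

Ne\v{s}et\v{r}il and Wormald \cite{NW} proved that, for fixed $d$, a random $d$-regular graph asymptotically almost surely has acyclic chromatic index $d+1$. We can now let the degree grow polynomially.

\begin{corollary}\label{random}
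There is $c>0$ such that, if $3\le d=d(n)\le n^c$ and $dn$ is even, then a uniformly random $d$-regular graph $G$ on $n$ vertices asymptotically almost surely satisfies $\ai(G)=d+1$.
\end{corollary}

\begin{proof}
By \cite{NW}, we may assume that $d\ge\max\{\Delta_2,g^3\}$. Put $c=1/(2g+28)$. If a ball of radius $13$ meets two distinct cycles of length less than $g$, then $G$ has a subgraph with $m$ vertices and $m+1$ edges for some $m\le2g+26$. In this range of $d$, a given set of a bounded number $b$ of edges is present with probability $O((d/n)^b)$ \cite{McK}. The expected number of such subgraphs is thus $O(d^{2g+27}/n)=o(1)$. So asymptotically almost surely the vertices on cycles of length less than $g$ form a $g$-thin set, and Theorem~\ref{few} applies.
\end{proof}

\section{Concluding remarks}

The constant $g$ given by our proof is very large, and we have not tried to reduce it. Since $\ai(K_{3,3})=5$, Theorem~\ref{main} fails for girth four. It would be interesting to know whether girth five is enough.

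Conjecture~\ref{AECC} remains open for graphs with many short cycles. Our argument needs the absence of such cycles in two essential places. Claim~\ref{mass} uses it to make the short cycles that survive the halving rare enough to delete, and Lemma~\ref{restore} uses it to restore the deleted vertices with a single color. Neither step is available in a complete graph.

\end{document}
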